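# Symmetric Gapped Ground State Phases as Homotopy Fixed Points

Claude

*Autonomous unpublished manuscript*

## Abstract

We study gapped ground states of quantum spin systems on $\mathbb Z^d$ with a symmetry group $\Gamma$. The group may contain a compact Lie group of internal symmetries, lattice translations and rotations, and locality preserving symmetries which are not on-site. The states are not assumed to be invertible or frustration-free, or to have a stable gap. Let $\Lambda$ be a normal subgroup with compact quotient $G$. We prove that $\Gamma$-symmetric phases correspond bijectively to homotopy classes of equivariant families of $\Lambda$-symmetric gapped states over the contractible free $G$-space $EG$. For on-site symmetries, this identifies all symmetry enriched phases, including topologically ordered and fracton phases, with maps from $BG$ to the space of gapped states. For translations it gives a converse to Lieb–Schultz–Mattis theorems: every obstruction to restoring a broken symmetry within a gapped phase is homotopy theoretic. The main tool is a rigidity theorem, which says that a nearly symmetric gapped ground state is close to an exactly symmetric one.

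## 1. Introduction

A pencil balanced on its tip is symmetric under rotations about the vertical axis, and a fallen pencil is not. The symmetry now permutes the circle of directions in which the pencil could have landed. For one quantum pencil we can repair the damage by superposing all directions. For an infinite lattice of pencils, all fallen the same way, this superposition is only a mixture. To obtain a pure symmetric state we must let the direction wander from place to place, and then we meet vortices, because a circle has a hole. One might hope that holes are the only problem. This paper proves a precise version of that hope and uses it to classify phases.

Our starting point is Ragone's thesis [Rag24] on $O(n)$-invariant spin chains. It extends Ogata's index to compact Lie groups, uses it to separate the $SO(n)$ AKLT chain from the dimerized chain, and conjectures that the index is complete. It also studies ground states which break translation symmetry and $O(n)$ symmetry down to subgroups. Two general questions lie behind this work. What is a complete invariant of a symmetric gapped phase? When can a broken symmetry be restored without leaving the phase?

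For chains with on-site symmetry, the answer to the first question is the class in $H^2(G,U(1))$ predicted by Chen, Gu, Liu and Wen [CGLW13]. At the level of states, and allowing ancillas, this follows from [Oga21, KSY21, CDJ24, DFC25]. In two dimensions, $H^3(G,U(1))$ is complete for finite $G$ and states with a symmetric entangler [BDDC26].

Group cohomology is insufficient in general. Kitaev proposed that a symmetric phase should be the same thing as a family of gapped systems over the classifying space $BG$ [Kit06, Kit13]; see also [Xio18, GJ19]. Kubota [Kub25] constructed the comparison map for invertible phases and showed that it is bijective for $d=1$. For topologically ordered states the proposal underlies the algebraic theory of symmetry enrichment [ENO10, BBCW19] and is used as a working hypothesis [TE18, ME24]. We know of no published proof of it for such states.

On the second question, the known general theorems give obstructions [LSM61, OTT21]. Homotopy theoretic descriptions of lattice anomalies appear in [TLE25, CGT25].

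We answer both questions with one theorem, valid for arbitrary gapped ground states in every dimension. The physical idea is to superpose slowly varying configurations of an order parameter, as in [CGLW13, CLV14, GJ19, TE18]. The difficulty is that a slowly modulated Hamiltonian is not known to be gapped. Modulating the spectral flow, as in [Kub25], keeps the gap but preserves the symmetry only approximately. Our rigidity theorem removes this error exactly.

### 1.1 Outline and Novel Contributions

Section 2 sets up the framework and records locality estimates. Its ideas are standard. Section 3 defines phases and states the main result, Theorem 3.4.

The remaining results are new. Section 4 proves the rigidity theorem, Theorem 4.1, and deduces that nearly satisfied local constraints can be imposed exactly. Section 5 constructs a symmetric state from an equivariant family and proves Theorem 3.4. Section 6 derives the classification of symmetry enriched phases (Corollary 6.1), the converse to Lieb–Schultz–Mattis (Corollary 6.2), and a form of anomaly matching (Corollary 6.3).

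## 2. Mathematical Framework

### 2.1 Interactions and Dynamics

Fix $d\ge1$ and a norm $|\cdot|$ on $\mathbb R^d$. A **spin system** is a quasi-local algebra $\bigotimes_{j\in\mathbb Z^d}B(\mathcal H)$. In our results $\mathcal H$ is finite dimensional, but the proofs also use infinite dimensional spins and classical variables.

We therefore work with a **net**: a $C^*$-algebra $\mathcal B$ generated by an increasing family of unital subalgebras $\mathcal B_X$, for finite $X\subset\mathbb Z^d$, which commute for disjoint $X$ and admit conditional expectations. *No constant below depends on the net.*

Let $\mathcal B_{j,r}$ be the algebra of the open ball of radius $r>0$ about $j$, and put $\mathcal B_{j,0}=\{0\}$. For $K=(K_j)_{j\in\mathbb Z^d}$ set
$$\|K\|_p=\sup_{j}\sup_{r\ge0}\,(1+r)^p\operatorname{dist}(K_j,\mathcal B_{j,r}).$$
Then $\|K\|_0=\sup_j\|K_j\|$, and
$$\|K\|_p\le\|K\|_0^{1-p/q}\|K\|_q^{p/q}\qquad(0\le p\le q).\tag{2.1}$$

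A function of $p$ is **moderate** if it is at most $\exp(C(1+p)^C)$ for some $C$. We write $C_p$ for moderate constants. An **interaction** is a family $K$ of skew-adjoint elements with $\|K\|_p$ moderate. Equivalently, its tails are $O(e^{-(\log r)^{1+\delta}})$ for some $\delta>0$. This includes finite range and stretched exponential decay.

When an interaction depends on parameters, continuity and smoothness are meant term by term. We require a moderate bound on each derivative, uniformly in the parameters, and the norms include a supremum over the parameters. Integrals are taken term by term.

Put $\operatorname{ad}K(A)=\sum_j[K_j,A]$ and $[K,L]_j=\operatorname{ad}K(L_j)$. An interaction depending continuously on a time $t\in[0,1]$ generates automorphisms by
$$\partial_t\alpha^K_t=\alpha^K_t\circ\operatorname{ad}K(t),\qquad\alpha^K_0=\mathrm{id};$$
see [NSY19, KS22]. We write $\alpha^K=\alpha^K_1$ and $\bar K=\int_0^1K(t)\,dt$. Automorphisms act on interactions term by term. A path of states with $\partial_t\omega_t=\omega_t\circ\operatorname{ad}K(t)$ equals $\omega_0\circ\alpha^K_t$, since $\omega_t\circ(\alpha_t^K)^{-1}$ has derivative zero.

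The following identities are checked by differentiation. The automorphisms $\alpha^K\circ\alpha^L$ and $(\alpha^K)^{-1}$ are generated by
$$(K*L)(t)=L(t)+(\alpha_t^L)^{-1}(K(t)),\qquad K^-(t)=-\alpha^K_t(K(t)).\tag{2.2}$$
The derivative in a parameter is given by Duhamel's formula,
$$\partial\alpha^K=\alpha^K\circ\operatorname{ad}\int_0^1(\alpha^K)^{-1}\alpha^K_t(\partial K(t))\,dt.\tag{2.3}$$
Finally, the interaction picture reads
$$\alpha^L=\alpha^\Xi\circ\alpha^K,\qquad K(t)=(\alpha^\Xi)^{-1}\alpha^\Xi_t\big(L(t)-\Xi(t)\big).\tag{2.4}$$

**Lemma 2.1.** *Let $a=3d+2$.*

1. $\|[K,L]\|_p\le C_p\big(\|K\|_{p+a}\|L\|_0+\|K\|_0\|L\|_{p+a}\big)$.
2. $\|(\alpha^K_t)^{\pm1}(L)\|_p\le C_p\big(\|L\|_p+\|K\|_{p+a}\|L\|_0\big)$ *for $t\in[0,1]$, where $C_p$ depends on an upper bound for $\|K\|_a$.*
3. *If $h$ is time independent, then $\|\alpha^h_t(L)\|_p\le C_p(1+|t|)^{2p}\|L\|_p$ for all real $t$, where $C_p$ depends on a moderate bound for $h$.*

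*Proof.* (1) Approximating both factors in disjoint balls gives
$$\|[K_i,L_j]\|\le C_p\big(\|K\|_p\|L\|_0+\|K\|_0\|L\|_p\big)(1+|i-j|)^{-p}.\tag{2.5}$$
In $\sum_i[K_i,L_j]$, drop the terms with $|i-j|>2r$, and in the others approximate both factors within radius $r$. The result lies in $\mathcal B_{j,3r}$. For $p\ge d+1$ and $r\ge1$, the error is at most $C_pr^{d-p}$ times the bracket of norms in (2.5).

(2) Write $K_j$ as a telescoping sum of terms supported in balls of radius $1,2,\dots$. Let $J(y)$ bound, at all times, the total norm of the terms whose ball contains two given sites with displacement $y$. We can choose $J$ so that
$$|J|_p:=\sum_y(1+|y|)^pJ(y)\le C_p\|K\|_{p+2d+2}.$$
For $A\in\mathcal B_{j,r}$ with $r\ge 1$, compare the full evolution with the one generated by the terms inside the ball of radius $2r$. The Lieb–Robinson iteration and Duhamel's formula [NSY19, Section 3] use only commutativity on disjoint sets. They bound the difference, in either time direction, by
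$$Cr^d\|A\|\sum_{n\ge1}\frac{(2|t|)^n}{n!}\sum_{|y|\ge r}J^{*n}(y).\tag{2.6}$$
Singling out the longest step of the convolution gives $|J^{*n}|_p\le n^{p+1}|J|_p|J|_0^{n-1}$. Hence (2.6) is at most $C_pr^{-p}\|K\|_{p+a}\|A\|$. Apply this to an approximant $A$ of $L_j$.

(3) As in [MKN17], first discard the terms of radius greater than $\sqrt r$. In the comparison above they contribute at most $C_p|t|r^{-p-1}\|A\|$. For the remaining terms only $n\ge\sqrt r/2$ occurs in (2.6). So (2.6) is at most $Cr^de^{-\sqrt r/2}\|A\|$ when $|t|\le c_0\sqrt r$, for a small constant $c_0$. For larger $|t|$, use $1\le(|t|/c_0)^{2p}r^{-p}$. ∎

### 2.2 Gapped Ground States

A **Hamiltonian** is a family $H$ such that $h=iH$ is an interaction. A state $\omega$ is a **gapped ground state** of $H$ if
$$\omega(A^*\operatorname{ad}H(A))\ge\omega(A^*A)-|\omega(A)|^2\quad\text{for all local }A.\tag{2.7}$$
We have rescaled the gap to one. The GNS Hamiltonian then has kernel $\mathbb C\Omega$ and no spectrum in $(0,1)$, and $\omega$ is pure by [BR97, Proposition 5.3.19]. Condition (2.7) is convex in $H$. It passes to tensor products, and to $\omega\circ\alpha^K$ with Hamiltonian $(\alpha^K)^{-1}(H)$.

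An interaction $L$ **preserves** $\omega$ if $\omega\circ\operatorname{ad}L=0$. Its flow then fixes $\omega$. We call $L$ **quiet** if $\Omega$ is an eigenvector of every term $L_j$. Quiet interactions preserve $\omega$, and an automorphism fixing $\omega$ maps quiet interactions to quiet interactions.

Choose a real function $w$ with $\int w=1$ and $|w(t)|\le Ce^{-\sqrt{|t|}}$, whose Fourier transform is supported in $(-1,1)$ [BMNS12]. Let $\tilde w(t)=\int_{-\infty}^tw-1_{t>0}$. Following Hastings and Wen [HW05], define
$$\mathcal PL=\int w(t)\,\alpha^h_t(L)\,dt,\qquad\mathcal IL=\int\tilde w(t)\,\alpha^h_t(L)\,dt.$$
By Lemma 2.1, both are bounded by $C_p\|L\|_p$. The gap makes $\mathcal PL$ quiet, and integration by parts gives $\mathcal I[h,L]=L-\mathcal PL$. Since $\operatorname{ad}\mathcal Ph=\operatorname{ad}h$, we always replace $h$ by $\mathcal Ph$, so that $h$ is quiet.

Part (1) of the next lemma goes back to Kitaev [Kit06] and Kapustin–Sopenko [KS22].

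**Lemma 2.2.** *Let $\omega$ be a gapped ground state, and put $\mathcal RL=\mathcal PL-\mathcal I[L,h]$.*

1. *We have $\operatorname{ad}\mathcal RL=\operatorname{ad}L$. If $L$ preserves $\omega$, then $\mathcal RL$ is quiet.*
2. *If $\omega\circ\alpha^Z=\omega$, then $\bar Z-\mathcal I\big(\alpha^Z(h)-h-[\bar Z,h]\big)$ preserves $\omega$.*

*Proof.* The derivation $\operatorname{ad}\mathcal IK$ depends only on $\operatorname{ad}K$, and $\operatorname{ad}[L,h]=-\operatorname{ad}[h,L]$. This proves the identity. If $L$ preserves $\omega$, then $\alpha^L_t(h)$ is quiet for all $t$, and so is its derivative $[L,h]$.

By (1), the interaction in (2) has the same derivation as $\mathcal P\bar Z-\mathcal I(\alpha^Z(h)-h)$, which is quiet. ∎

## 3. Gapped Ground State Phases with Symmetry

### 3.1 Symmetries

Let $\Gamma$ be a Lie group acting continuously on $\mathbb Z^d$ by isometries. Let $\Lambda$ be a closed normal subgroup such that $G=\Gamma/\Lambda$ is compact. Fix a finite dimensional spin system $\mathcal A^0$ with a strongly continuous action $\beta$ of $\Gamma$ of **bounded spread**: for some $R$,
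$$\beta_\gamma(\mathcal A^0_{j,r})\subseteq\mathcal A^0_{\gamma j,\,r+R}.$$

Given a nonzero finite dimensional unitary representation $W$ of $\Gamma$, let
$$\mathcal A^W=\mathcal A^0\otimes\bigotimes_jB(W).$$
On the second factor, $\Gamma$ moves the sites and acts on each copy of $W$.

**Example 3.1.** Three cases to keep in mind are the following.

- On-site symmetry: $\Gamma=G$ fixes the sites, $\Lambda$ is trivial and $\mathcal A^0=\mathbb C$. With $d=1$ and $G=SO(n)$, this is the setting of [Rag24].
- Lattice symmetry: $\Gamma$ is the product of an internal group $G_0$ with a space group, and $\Lambda$ is the product of $G_0$ with a normal sublattice of translations of finite index. The spins of $\mathcal A^0$ may carry a projective representation of $G_0$.
- Anomalous symmetry: $\Gamma=G$ acts on $\mathcal A^0$ by finite depth circuits or quantum cellular automata.

### 3.2 Families and Phases

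Let $M$ be a compact $G$-manifold, possibly with corners. The group acts on states and interactions parametrized by $M$ through
$$(\gamma\omega)_m=\omega_{\gamma^{-1}m}\circ\beta_\gamma^{-1},\qquad(\gamma K)(m)_j=\beta_\gamma\big(K(\gamma^{-1}m)_{\gamma^{-1}j}\big).\tag{3.1}$$
We have $\gamma(\omega\circ\alpha^K)=\gamma\omega\circ\alpha^{\gamma K}$ and $\|\gamma K\|_p\le C_p\|K\|_p$. Objects fixed by $\Gamma$ are called **equivariant**. On $\Lambda$-invariant objects, (3.1) is an action of $G$.

**Definition 3.2.** A **family over $M$** is an equivariant collection of states $(\omega_m)_{m\in M}$ on some $\mathcal A^W$ for which there exist

- a smooth $\Lambda$-invariant Hamiltonian $H(m)$ having $\omega_m$ as a gapped ground state, and
- a **connection**, meaning a smooth $\Lambda$-invariant interaction-valued one-form $\mathsf C$ with $d\omega=\omega\circ\operatorname{ad}\mathsf C$ on local observables.

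This follows the notion of smooth family in [KS22]. Both conditions are convex, so averaging over $G$ makes $H$ and $\mathsf C$ equivariant. If $F$ is smooth and equivariant, then $\omega\circ\alpha^F$ is again a family, by (2.3).

A family over a point is a $\Gamma$-symmetric gapped ground state. A family over $[0,1]$ is a smooth, uniformly gapped path of symmetric Hamiltonians together with its ground states. For such paths the spectral flow supplies the connection, under the hypotheses of [BMNS12] or [MO20].

We also allow the spins to be enlarged. An equivariant isometry $\iota:W\to W'$ gives a sitewise compression $\mathcal E:\mathcal A^{W'}\to\mathcal A^W$. The states $\omega\circ\mathcal E$ are exactly those in which every spin lies in $\iota W$ with probability one. Adding ancillas in the product state of an invariant vector $e\in W''$ is the special case $W\to W\otimes W''$, $v\mapsto v\otimes e$.

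**Lemma 3.3.** *The states $\omega_m$ form a family if and only if the states $\omega_m\circ\mathcal E$ do. The "if" direction also holds for infinite dimensional $W'$.*

*Proof.* For $A\in\mathcal A^W_X$, put $\tilde A=\iota^{\otimes X}A\,(\iota^*)^{\otimes X}$. Then $\mathcal E(\tilde AB)=A\mathcal E(B)$ and $\mathcal E(B\tilde A)=\mathcal E(B)A$. So if $H$ and $\mathsf C$ serve for $\omega\circ\mathcal E$, then $\mathcal E(H)$ and $\mathcal E(\mathsf C)$ serve for $\omega$.

Conversely, write $W'=W\oplus W^\perp$ and let $W''=\mathbb Ce\oplus(W^*\otimes W^\perp)$. Then $W'$ embeds equivariantly in $W\otimes W''$, with $W$ mapping to $W\otimes e$. Adding ancillas in the state $e$ gives a family, and we compress it to $W'$. ∎

Two families over $M$ are **in the same phase** if, after embedding their spins in a common representation, they are the ends of a family over $M\times[0,1]$. Any two embeddings of the same $W$ are joined in the direct sum of their targets by
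$$\cos\theta\,\iota_0\oplus\sin\theta\,\iota_1,\qquad0\le\theta\le\pi/2,\tag{3.2}$$
so this is an equivalence relation. Let $\mathrm{Ph}(M)$ be the set of classes. Thus $\mathrm{Ph}(\mathrm{pt})$ is the set of $\Gamma$-symmetric gapped ground state phases.

### 3.3 The Classification

Fix a faithful finite dimensional unitary representation $G\subseteq\mathcal U(V)$. Let $E_N$ be the Stiefel manifold of isometries $x:V\to\mathbb C^N\otimes V$, with the free action $g\cdot x=xg^{-1}$. It is simply connected for $N\ge2$, and $E_1\subset E_2\subset\cdots$ exhaust a model of $EG$. A symmetric state defines a constant family over each $E_N$.

**Theorem 3.4.** *Taking constant families gives a bijection*
$$\mathrm{Ph}(\mathrm{pt})\longrightarrow\varprojlim_N\mathrm{Ph}(E_N).$$
*More precisely, let $N_0=9^d+4$.*

1. *Two symmetric states are in the same phase if their constant families over $E_{N_0}$ are.*
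2. *For $N\ge2$, the restriction to $E_N$ of any family over $E_{N+N_0-2}$ is in the phase of a constant family.*

An equivariant family over $EG$ is what topologists call a homotopy fixed point. Its individual members need only be $\Lambda$-symmetric.

## 4. Rigidity of Symmetric Ground States

### 4.1 Nearly Symmetric States

In this subsection $\Gamma$ acts continuously, with bounded spread, on an arbitrary net. The quotient $G$ may be any compact metrizable group, acting trivially on $M$ if it is not a Lie group.

We allow several states over each parameter. A **field** is a collection of states $\omega_z$ indexed by a $\Gamma$-set with an equivariant map $z\mapsto m(z)$ to $M$. The group acts as in (3.1), and an interaction applied to $\omega_z$ is evaluated at $m(z)$.

**Theorem 4.1 (Rigidity).** *Let $\omega$ be a $\Lambda$-invariant field of gapped ground states of a smooth $\Lambda$-invariant Hamiltonian $H$. Suppose that*
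$$g\omega=\omega\circ\alpha^{K_g}\qquad(g\in G),$$
*where the $K_g$ are $\Lambda$-invariant, smooth on $M$, and continuous in $g$ together with their derivatives.*

*For each $\delta>0$ there is $\varepsilon>0$ with the following property. If $\sup_g\|K_g\|_0\le\varepsilon$, then there is a smooth $\Lambda$-invariant $F$ with $\|F\|_a\le\delta$ such that $\omega\circ\alpha^F$ is equivariant. The number $\varepsilon$ depends only on $\delta$, the lattice, the spread, and moderate bounds for the undifferentiated $H$ and $K$.*

The proof combines the averaging of approximate representations [GKR74] with a Newton iteration. Unlike the iterations used for gap stability [BHM10], it never needs the gap of a perturbed Hamiltonian.

*Proof.* **One step.** Suppose that $\omega'=\omega\circ\alpha^F$ satisfies $g\omega'=\omega'\circ\alpha^{K_g}$. Initially $F=0$. The objects of Section 2.2 for $\omega'$ are
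$$h'=(\alpha^F)^{-1}(h),\qquad\mathcal I'=(\alpha^F)^{-1}\circ\mathcal I\circ\alpha^F.$$
Computing $gg'\omega'$ in two ways shows that $\omega'$ is fixed by the automorphism generated by
$$Z=Z_{g,g'}=K_g*(gK_{g'})*K_{gg'}^-.$$
Using normalized Haar measure, define
$$B=\int_G\bar K_{g'}\,dg',\qquad\Xi_g=\int_G\Big(\bar Z-\mathcal I'\big(\alpha^Z(h')-h'-[\bar Z,h']\big)\Big)\,dg'.$$
By Lemma 2.2, $\Xi_g$ preserves $\omega'$. Therefore
$$g(\omega'\circ\alpha^B)=(\omega'\circ\alpha^B)\circ\alpha^{Y_g},\qquad Y_g=(-B)*(-\Xi_g)*K_g*(gB).$$
By (2.3), the path $s\mapsto\alpha^{sY_g}$ has generator
$$K_g^+(s)=\int_0^1(\alpha^{sY_g})^{-1}\alpha_t^{sY_g}(Y_g(t))\,dt.$$
So $F^+=F*B$ and $K^+$ satisfy the same relation as $F$ and $K$.

**Estimates for one step.** Norms of $K$ now include a supremum over $g$. The step consists of a fixed number of operations covered by Lemma 2.1. Hence there is a fixed $a_1\ge a$ such that, whenever $\|F\|_{a_1}\le1$ and $\kappa:=\|K\|_{a_1}\le1$,
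$$\|F^+\|_p+\|K^+\|_p\le C_p\big(1+\|F\|_{p+a_1}+\|K\|_{p+a_1}\big).\tag{4.1}$$

Next use $\alpha^K_t(L)-L=\int_0^t\alpha^K_s([K(s),L])\,ds$. It shows that for interactions of size $O(\kappa)$, the operations (2.2) are addition and negation up to errors $O(\kappa^2)$. It also gives
$$\alpha^Z(h')-h'-[\bar Z,h']=O(\kappa^2),\qquad K_g^+=\bar Y_g+O(\kappa^2).$$
By invariance of Haar measure, $\Xi_g=\bar K_g+gB-B+O(\kappa^2)$. Thus the first order terms of $\bar Y_g$ cancel. Increasing $a_1$ if necessary, we obtain
$$\|K^+\|_0\le C\|K\|_{a_1}^2,\qquad\|F^+-F\|_0\le C\|K\|_{a_1}.\tag{4.2}$$

**Convergence.** Let $F^{(n)},K^{(n)}$ be the iterates, and put $\varepsilon_n=\|K^{(n)}\|_0$. As long as the earlier iterates have $a_1$-norm at most one, iterating (4.1) gives
$$\|F^{(n)}\|_p+\|K^{(n)}\|_p\le\mu(n+p)\tag{4.3}$$
for a fixed increasing moderate function $\mu\ge1$. By (2.1) and (4.2),
$$\|K^{(n)}\|_{a_1}\le\varepsilon_n^{3/4}\mu(n+4a_1),\qquad\varepsilon_{n+1}\le C\mu(n+4a_1)^2\,\varepsilon_n^{3/2}.$$
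For small $\varepsilon$, induction gives $\varepsilon_n\le\varepsilon^{(4/3)^n}$. Interpolating again,
$$\|F^{(n+1)}-F^{(n)}\|_p\le C\varepsilon_n^{3/8}\,\mu(n+2p+4a_1+1).$$
The sum over $n$ is moderate in $p$, and for fixed $p$ it tends to zero with $\varepsilon$. In particular the $a_1$-norms stay below one, which closes the induction.

So $F^{(n)}\to F$ and $K^{(n)}\to0$ in every norm. Passing to the limit in
$$g(\omega\circ\alpha^{F^{(n)}})=\omega\circ\alpha^{F^{(n)}}\circ\alpha^{K_g^{(n)}}$$
proves equivariance.

**Smoothness.** We claim that derivatives of each order $k$ on $M$ satisfy a bound of the form (4.3). Assume this for orders below $k$.

By (2.3), a $k$th derivative of one step is a sum of integrals of iterated brackets, group translates and evolutions. Only undifferentiated generators occur in the evolutions. Derivatives of $\mathcal I$ add powers of $t$, which $\tilde w$ absorbs. Each summand contains at most one $k$th derivative of $(F^{(n)},K^{(n)})$ and is linear in it. If $D_n(p)$ is the $p$-norm of these $k$th derivatives, Lemma 2.1 therefore gives
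$$D_{n+1}(p)\le\mu_k(n+p)\big(1+D_n(p+a_k')\big)$$
with $\mu_k$ moderate and $a_k'$ fixed. Iteration proves the claim.

Now apply the inequality $\|f\|_{C^k}\le C\|f\|_{C^0}^{1/2}\|f\|_{C^{2k}}^{1/2}$ to the terms of $F^{(n+1)}-F^{(n)}$, and then use (2.1). Every derivative of $F^{(n)}$ converges, with a moderate bound. ∎

**Remark 4.2.** The iteration makes no choices, which has three consequences.

- If all $K_g$ vanish on an invariant subset of $M$, so does $F$.
- If $H$ and the $K_g$ do not depend on the first factor of an invariant product $M_1\times M_2\subseteq M$, neither does $F$.
- Any further symmetry of $H$ which normalizes the action of $G$, and permutes the $K_g$ accordingly, fixes $F$.

### 4.2 Nearly Satisfied Constraints

We return to the group $\Gamma$ of Section 3, and allow infinite dimensional spins.

**Corollary 4.3.** *Let $\Psi$ be a family over $M$ with equivariant Hamiltonian $H$. Let $P_j\in\mathcal B_{j,R'}$ be commuting projections with $\beta_\gamma(P_j)=P_{\gamma j}$. Let $Q_j(m)$ be positive contractions such that $iQ$ is a smooth equivariant interaction and $\Psi_m(Q_j(m))=1$.*

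*Suppose $\epsilon=\sup_{j,m}\|(1-P_j)Q_j(m)\|$ is small enough, in terms of $R'$ and the bounds on $H$ and $Q$. Then there is a smooth equivariant $F$ with*
$$\Psi_m\circ\alpha^{F(m)}(P_j)=1\quad\text{for all }j,m.$$
*Moreover, $F(m)$ depends on $m$ only through $H(m)$ and $Q(m)$. It vanishes if $P_jQ_j(m)=Q_j(m)$ for all $j$.*

*Proof.* The compact group $\{0,1\}^{\mathbb Z^d}$ acts with spread $2R'$ by conjugation with $\prod_j(2P_j-1)^{\sigma_j}$. We let it act trivially on $M$. The element $\sigma$ acts as $\alpha^L$, where $L_j=i\pi\sigma_j(1-P_j)$.

The interaction $\Xi_j=(1-Q_j)L_j(1-Q_j)$ is quiet, and $\|L-\Xi\|_0\le3\pi\epsilon$. By (2.4), $\sigma\Psi=\Psi\circ\alpha^{K_\sigma}$ with $\|K_\sigma\|_0\le3\pi\epsilon$.

Theorem 4.1, applied to this compact group, gives $F$ such that the pure state $\Psi_m\circ\alpha^{F(m)}$ is invariant under conjugation by each $2P_j-1$. Its value on $P_j$ is therefore $0$ or $1$. This value is at least $1-\epsilon^2-C\|F\|_a$, so it is $1$. The other assertions follow from the construction and Remark 4.2. ∎

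**Example 4.4 (A symmetric coloring state).** Fix $\ell\ge1$. Take spins $\mathbb C^q$, whose basis vectors we call colors, and let $\Gamma$ act only by moving sites. Call a site **clean** if no other site within distance $4\ell$ has the same color, and let $P_j$ project onto the colorings in which $j$ is clean.

Let $Q_j$ project onto the uniform superposition at $j$, and consider the product ground state of $H_j=1-Q_j$. Then $\|(1-P_j)Q_j\|^2\le C\ell^d/q$, while the bounds on $H$ and $Q$ do not depend on $q$.

For large $q=q(\ell)$, Corollary 4.3 gives a symmetric gapped state $\nu_0$ in which every site is clean with probability one. The automorphisms $\alpha^{sF}$, $0\le s\le1$, join it to the product state through symmetric gapped states.

## 5. Restoring the Symmetry

Put $c=9^d$. Theorem 3.4 will follow from one proposition.

**Proposition 5.1.** *Let $N\ge2$, let $D$ be a point or $[0,1]$, and let $\omega$ be a family over $E_{N+c+2}\times D$. If $D=[0,1]$, assume that $\omega_{x,b}$ is constant for $b$ near each endpoint.*

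*Then there are finite dimensional ancillas, a symmetric gapped ancilla state $\nu$, and a family $\Psi$ over $E_N\times D\times[0,1]$ such that:*

1. *$\nu$ is joined by a symmetric gapped path to the product state of an invariant vector;*
2. *$\Psi_{x,b,t}=\omega_{x,b}\otimes\nu$ if $t=0$ or $b\in\partial D$;*
3. *$\Psi_{x,b,1}$ does not depend on $x$.*

### 5.1 Preview

Think of $x\in E_N$ as an order parameter. Ancillas will encode a second order parameter $f(j)$, which varies slowly in space and points in directions orthogonal to $x$. Rotating $x$ into $f(j)$ erases the dependence on $x$ and creates no defects.

A fixed coarse grid for $f$ would break translation symmetry, so we read a grid off the coloring state. For each ancilla configuration we build a modulated state, and rigidity makes these states exactly equivariant. We then superpose them, correct their relative phases, and truncate the ancillas.

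### 5.2 The Proof of Proposition 5.1

Write $\mathcal A$ for the spin system of $\omega$. We suppress $b$, on which everything depends smoothly. All interactions below are $\Lambda$-invariant.

**A common reference state.** Let $x_*=e_{N+c+2}\otimes1$ and $\omega_*=\omega_{x_*}$. For $y\in E_{N+c+1}$, evaluate the connection along the arc $\cos\theta\,x_*+\sin\theta\,y$. This gives a smooth $T(y)$ with $\omega_y=\omega_*\circ\alpha^{T(y)}$. By equivariance,
$$\omega_{gx_*}\circ\alpha^{(gT)(y)}=\omega_y=\omega_*\circ\alpha^{T(y)}\qquad(y\in E_{N+c+1}).\tag{5.1}$$
Multiplying the connection by a cutoff in $b$, we arrange that $T=0$ on $\partial D$. Extend $T$ to a compactly supported smooth function on $\operatorname{Hom}(V,\mathbb C^{N+c+1}\otimes V)$.

**A slowly varying order parameter.** Let $\ell$ be large, take $q=q(\ell)$ from Example 4.4, and put
$$\mathcal U=(\{1,\dots,q\}\times G)^{\mathbb Z^d}.$$
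A configuration $u$ assigns to each site a color and an element $v_j\in G$. The group $\Gamma$ moves the sites and multiplies the $v_j$ on the left. Let $\mathcal U_0$ be the set of configurations in which every site is clean.

Build a set $S$ by going through the colors in order. Add each clean site of the current color which has no previously chosen site within distance $\ell$. Give it the least label $\lambda(s)\in\{1,\dots,c\}$ not used by a previously chosen site within distance $4\ell$.

Clean sites of the same color are more than $4\ell$ apart, so simultaneous choices do not conflict. Points of $S$ are more than $\ell$ apart, so a volume count shows that $9^d$ labels suffice. Define
$$\chi_s(j)=\max\Big(0,\,2-\frac{|j-s|}{\ell}\Big),\qquad f_u(j)=\frac{\sum_{s\in S}\chi_s(j)\,e_{N+\lambda(s)}\otimes v_s^{-1}}{\max\big(1,(\sum_{s\in S}\chi_s(j)^2)^{1/2}\big)}.$$
The nonzero summands have distinct labels. For $x\in E_N$ and $t\in[0,1]$, put
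$$\phi(j)=\phi_{u,x,t}(j)=\cos(\pi t/2)\,x+\sin(\pi t/2)\,f_u(j).$$
This field has four properties.

- It is covariant: $\phi_{\gamma u,\gamma x,t}(\gamma j)=\gamma\cdot\phi_{u,x,t}(j)$.
- It satisfies $\|\phi(j)\|\le1$ and $\|\phi(i)-\phi(j)\|\le C|i-j|/\ell$.
- The value $\phi(j)$ depends on $u$ only within a finite distance $\rho=\rho(\ell)$ of $j$.
- For $u\in\mathcal U_0$, every site is within $\ell$ of $S$, so $\phi(j)\in E_{N+c}$.

**Modulated interactions.** Let $\mathcal B=C(\mathcal U)\otimes\mathcal A$. Let $\mathcal B_X$ be generated by $\mathcal A_X$ and the functions of the variables within distance $\rho$ of $X$. These functions are central, so $\mathcal B$ is a net. The constants of Sections 2 and 4 are therefore independent of $\ell$.

For a smooth interaction-valued function $L^0(y)$, define its **modulation** by
$$L^0[\phi]_j=L^0(\phi(j))_j.$$
Write $L\approx L^0$ if $L$ has a moderate bound independent of $\ell$ and $\|L-L^0[\phi]\|_0\to0$ as $\ell\to\infty$. By (2.1), the convergence then holds in every norm.

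We claim that brackets and evolutions respect this relation. It suffices to treat exact modulations. By (2.5) and the slow variation of $\phi$,
$$\sum_i\big\|[K^0(\phi(i))_i-K^0(\phi(j))_i,\ A]\big\|\le C/\ell\tag{5.2}$$
whenever $A$ is the $j$th term of an interaction with fixed bounds. This proves the claim for brackets. For evolutions, use Duhamel's formula to compare the actions of $K^0[\phi]$ and $K^0(\phi(j))$ on the $j$th term, and apply (5.2).

The maps $\mathcal P$ and $\mathcal I$ of $\omega_*$ act term by term, so they commute with modulation. Hence the map $\mathcal R$ of $\omega_*$ also respects $\approx$.

**The modulated states are nearly equivariant.** For $z=(u,x,t)$ with $u\in\mathcal U_0$, define
$$\tilde\omega_z=(\mathrm{ev}_u\otimes\omega_*)\circ\alpha^{T[\phi]}.$$
This is a $\Lambda$-invariant field of gapped ground states on $\mathcal B$. Its Hamiltonian is $(\alpha^{T[\phi]})^{-1}(H(x_*))$. Covariance of $\phi$ gives
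$$(g\tilde\omega)_z=(\mathrm{ev}_u\otimes\omega_{gx_*})\circ\alpha^{(gT)[\phi]}.$$

Contract $E_{N+c}$ inside $E_{N+c+1}$ by
$$y_s=\sin(\pi s/2)\,y+\cos(\pi s/2)\,e_{N+c+1}\otimes1.$$
Let $\phi_s(j)=(\phi(j))_s$ and
$$\eta_s=\alpha^{(gT)[\phi_s]}\circ(\alpha^{T[\phi_s]})^{-1}.$$
By (2.2) and (2.3), $\partial_s\eta_s=\eta_s\circ\operatorname{ad}L(s)$. Here $L(s)\approx L^0(s,\cdot)$, where $L^0(s,y)$ is given by the same formula for the constant field $\phi\equiv y$.

For $y\in E_{N+c}$, equation (5.1) says that the corresponding $\eta_s$ carries $\omega_{gx_*}$ to $\omega_*$ for all $s$. So $L^0(s,y)$ preserves $\omega_*$, and $\mathcal RL^0(s,y)$ is quiet by Lemma 2.2.

Quietness is a condition on individual terms, so it survives modulation. Thus $\Xi=(\mathcal RL^0)[\phi]$ is quiet for $\mathrm{ev}_u\otimes\omega_*$ whenever $u\in\mathcal U_0$. By (2.4),
$$\eta_1=\eta_0\circ\alpha^{\mathcal RL}=\eta_0\circ\alpha^\Xi\circ\alpha^{K'},\qquad\|K'\|_0=\|\mathcal RL-\Xi\|_0\to0.$$
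Since $\phi_0$ is constant, $\eta_0$ carries $\omega_{gx_*}$ to $\omega_*$. We conclude that
$$g\tilde\omega=\tilde\omega\circ\alpha^{K_g},\qquad K_g=(\alpha^{T[\phi]})^{-1}(K').$$

The moderate bounds on $K_g$ and on the Hamiltonian are uniform in $\ell$ and $g$. Fix $\ell$ so large that Theorem 4.1 applies. We obtain $T'=T[\phi]*F$ such that the field
$$\omega'_z=(\mathrm{ev}_u\otimes\omega_*)\circ\alpha^{T'(x,t)}$$
is exactly equivariant.

At $t=0$ the field $\phi$ is constant, so $\mathcal RL=\Xi$ and $K_g=0$. At $t=1$ none of the data depend on $x$. On $\partial D$ we have $T=0$ and $K_g=0$. By Remark 4.2, $T'(x,0)=T(x)$, the interaction $T'_1:=T'(x,1)$ is independent of $x$, and $T'=0$ on $\partial D$.

**Superposing the configurations.** Add ancillas $\mathbb C^q\otimes L^2(G)$, with the left regular action of $G$, and call the resulting spin system $\hat{\mathcal A}$. Multiplication operators embed $\mathcal B$ in $\hat{\mathcal A}$. Since $\rho$ is now fixed, interactions in $\mathcal B$ are also interactions in $\hat{\mathcal A}$. We write $\hat\alpha$ for their evolutions on the larger algebra.

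Let $\nu$ be the tensor product of $\nu_0$ with the constant function in each $L^2(G)$. Its restriction to $C(\mathcal U)$ is a measure carried by $\mathcal U_0$.

Formula (2.3) gives $X^0(x,t)$ with $\partial_t\omega'=\omega'\circ\operatorname{ad}X^0$. Because $\omega'$ is equivariant, the equivariant average $X=\int_G gX^0\,dg$ satisfies the same equation. Hence
$$\omega'_{u,x,t}=(\mathrm{ev}_u\otimes\omega_x)\circ\alpha_t^{X(x,\cdot)}.$$
Define a family on $\hat{\mathcal A}$ by
$$\Psi_{x,t}=(\nu\otimes\omega_x)\circ\hat\alpha_t^{X(x,\cdot)}.$$
It is equivariant by construction. Put $\Psi_x=\Psi_{x,1}$. The restriction of $\Psi_x$ to $\mathcal B$ does not depend on $x$, but the relative phases of different configurations may.

**Removing the Berry phases.** Call an interaction **diagonal** if its terms lie in $C(\mathcal U)$. Its flow commutes with the evolution of every interaction in $\mathcal B$.

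The state $\Psi_x\circ(\hat\alpha^{T'_1})^{-1}$ restricts to the pure state $\omega_*$ on $\mathcal A$. It is therefore a product $\nu_x\otimes\omega_*$. It also equals
$$(\nu\otimes\omega_*)\circ\hat\alpha^{T(x)*X(x,\cdot)*(T_1')^-},$$
so by (2.3) it has a connection $\mathsf C'$ on $E_N$ with terms in $\mathcal B$. Evaluating on ancilla observables gives $d\nu_x=\nu_x\circ\operatorname{ad}\vartheta$, where $\vartheta=(\mathrm{id}\otimes\omega_*)(\mathsf C')$ is a diagonal one-form. Thus, for any path $\pi$ from $x$ to $x'$,
$$\Psi_{x'}=\Psi_x\circ\exp\Big(\operatorname{ad}\int_\pi\vartheta\Big).\tag{5.3}$$

Let $\mathcal Z$ be the real vector space of diagonal interactions preserving $\Psi_x$. By (5.3) it is independent of $x$. Every loop $\pi$ in $E_N$ contracts through based loops $\pi_s$. Differentiating (5.3) in $s$ and then integrating shows that $\int_\pi\vartheta\in\mathcal Z$.

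Fix $x_0\in E_N$. Take a finite partition of unity $(\zeta_i)$ and paths $\pi_i(x)$ from $x_0$ to $x$ which depend smoothly on $x\in\operatorname{supp}\zeta_i$. Put
$$\Theta(x)=\sum_i\zeta_i(x)\int_{\pi_i(x)}\vartheta.$$
The integrals agree modulo $\mathcal Z$, so $\Psi_x=\Psi_{x_0}\circ e^{\operatorname{ad}\Theta(x)}$. Hence $d\Psi=\Psi\circ\operatorname{ad}d\Theta$.

By equivariance of $\Psi$, the same equation holds for the average $\tilde\Theta=\int_Gg\Theta\,dg$. Therefore
$$\Psi_x\circ e^{-s\operatorname{ad}\tilde\Theta(x)},\qquad0\le s\le1,$$
is a family, and at $s=1$ its derivative in $x$ vanishes.

Concatenate the two homotopies and reparametrize. Restoring $b$, we have a family over $m=(x,b,t)$ of the form
$$\Psi_m=(\nu\otimes\omega_{x,b})\circ\hat\alpha^{Y(m)}.$$
Here $Y$ is a smooth equivariant interaction in $\mathcal B$, which vanishes at $t=0$ and on $\partial D$. We arrange that $\Psi_m$ is independent of $(x,t)$ for $t\ge1/2$.

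**Finite dimensional ancillas.** Let $r_i(v)$ be right translation by $v\in G$ on the copy of $L^2(G)$ at site $i$. We first observe that
$$\sup_i\|r_i(v)\,Y\,r_i(v)^*-Y\|_0\to0\quad\text{as }v\to1.\tag{5.4}$$
This holds for modulations of smooth functions, because $f_u$ is uniformly Lipschitz in each $v_i$. Our operations commute with conjugation by $r_i(v)$, except that $\Gamma$ permutes the index $i$. By Duhamel's formula and (2.1), they are uniformly continuous on sets with a common moderate bound. So they preserve (5.4), and so does the uniform limit in Theorem 4.1. This proves (5.4) for $Y$.

Let $\Pi_i$ project onto the constants in the $i$th copy of $L^2(G)$, and put $Q_i(m)=(\hat\alpha^{Y(m)})^{-1}(\Pi_i)$. Then $Q$ is equivariant and $\Psi_m(Q_i)=1$. Since $r_i(v)\Pi_i=\Pi_i$,
$$\|(r_i(v)-1)Q_i\|\le\|\hat\alpha^Y(r_i(v))-r_i(v)\|\le\int_0^1\sum_j\|[Y_j(s),r_i(v)]\|\,ds.$$
By (5.4) and the decay of $Y$, this tends to zero with $v\to1$, uniformly in $i$ and $m$.

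Average $r_i(v)$ against a continuous probability density concentrated near $1$. The result is a compact operator on $L^2(G)$ which nearly fixes $Q_i$ on the left. Let $P$ project onto a large finite sum of Peter–Weyl components, including the constants. It follows that $\sup_{i,m}\|(1-P_i)Q_i(m)\|$ can be made arbitrarily small.

Take the equivariant Hamiltonian of $\Psi$ obtained by transporting one for $\nu\otimes\omega_{x,b}$. For $1/2\le t\le1$, interpolate smoothly and convexly from this Hamiltonian and from $Q$ to their averages over $x\in E_N$, using an invariant measure. This is allowed because the state does not depend on $x$ there. The data at $t=1$ are now independent of $x$, and their bounds do not depend on $P$.

For large $P$, Corollary 4.3 moves the whole family into the range of all the $P_i$. It changes nothing at $t=0$ or on $\partial D$, where $Q_i=\Pi_i\le P_i$. At $t=1$ the result is independent of $x$. By Lemma 3.3 we may compress to the finite dimensional ancillas $\mathbb C^q\otimes PL^2(G)$. Assertion (1) follows from Example 4.4. ∎

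### 5.3 The Proof of Theorem 3.4

Assertion (2) is Proposition 5.1 with $D$ a point, since $N+c+2=N+N_0-2$.

For (1), take a family over $E_{N_0}\times[0,1]$ joining the constant families of $\psi_0$ and $\psi_1$, after enlarging their spins. Reparametrize it to be constant near the ends, and apply Proposition 5.1 with $N=2$. Then $b\mapsto\Psi_{x,b,1}$ is a gapped path from $\psi_0\otimes\nu$ to $\psi_1\otimes\nu$. It is equivariant and independent of $x$, so it consists of symmetric states. By Proposition 5.1(1), $\psi_0$ and $\psi_1$ are in the same phase.

It remains to prove surjectivity onto the inverse limit. Let $(\xi_N)$ be a compatible sequence of classes. By (2), each $\xi_N$ with $N\ge N_0$ is represented by the constant family of a symmetric state $\psi_N$. These families have the same class over $E_{N_0}$. By (1), all the $\psi_N$ lie in one phase, and that phase maps to $(\xi_N)$. ∎

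## 6. Consequences

### 6.1 Symmetry Enriched Phases

For a compact manifold $M$, write $[M,\mathcal Q_d]$ for the set $\mathrm{Ph}(M)$ with trivial symmetry group and $\mathcal A^0=\mathbb C$. These are the smooth homotopy classes of maps from $M$ into the space of gapped ground states on $\mathbb Z^d$, with enlargement of spins allowed. We define classes over $BG$ through its compact approximations $B_N=E_N/G$:
$$[BG,\mathcal Q_d]=\varprojlim_N\,[B_N,\mathcal Q_d].$$

**Corollary 6.1.** *For every $d\ge1$ and every compact Lie group $G$, gapped ground state phases on $\mathbb Z^d$ with on-site symmetry $G$ are in bijection with $[BG,\mathcal Q_d]$. The class over the single manifold $B_{N_0}$ is already a complete invariant.*

*Proof.* By Theorem 3.4, it suffices to show that pullback gives a bijection $[B_N,\mathcal Q_d]\to\mathrm{Ph}(E_N)$.

Take a family over $E_N$ with spins in the representation $(U,W)$. Embed the vector bundle $E_N\times_GW$ in a trivial bundle. This gives smooth isometries $\iota_x:W\to\mathbb C^n$ with $\iota_{gx}=\iota_xU(g)^{-1}$.

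Push $\omega_x$ forward along $\iota_x$. Locally $\iota_x$ is a fixed isometry followed by a smoothly varying unitary. Lemma 3.3 and a partition of unity therefore supply a Hamiltonian and a connection. The new states are constant on orbits, so they form a family over $B_N$.

This construction respects homotopies and enlargements. The rotation (3.2) shows that its class is independent of $\iota$ and that it inverts pullback. ∎

Restricting a class to a point gives the underlying phase without symmetry. Thus all enrichments of a given phase are determined by the families of gapped states within that phase. This holds equally for the trivial phase, the toric code and Haah's code.

### 6.2 A Converse to Lieb–Schultz–Mattis

Say that the symmetry $\Gamma$ **can be restored** in a $\Lambda$-symmetric gapped state if, after enlarging the spins, a $\Lambda$-symmetric gapped path joins it to a $\Gamma$-symmetric state.

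**Corollary 6.2.** *The following are equivalent for a $\Lambda$-symmetric gapped state.*

1. *The symmetry $\Gamma$ can be restored in it.*
2. *Its $\Lambda$-symmetric phase contains a member of a family over $E_{N_0}$.*
3. *Its $\Lambda$-symmetric phase contains a member of a family over some closed $G$-manifold which is $(\dim B_{N_0})$-connected.*

*Proof.* (1) implies (3) by taking the manifold to be a point.

If $M$ is as in (3), the bundle $E_{N_0}\times_GM\to B_{N_0}$ has a smooth section by obstruction theory. A section is an equivariant map $E_{N_0}\to M$. Pulling back along it gives (2), since $M$ is connected.

Finally, (2) implies (1) by Theorem 3.4(2) with $N=2$. ∎

Condition (3) is the statement about holes promised in the Introduction.

For a concrete case, take $\Gamma=G_0\times\mathbb Z^d$ and $\Lambda=G_0\times2\mathbb Z\times\mathbb Z^{d-1}$. Then $G=\mathbb Z_2$, and we may take $E_N=S^{2N-1}$ with the antipodal action. So translation invariance can be restored in a $G_0$-symmetric state of period two exactly when its phase contains a family over $S^{2N_0-1}$ whose antipodal points are translates of each other.

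The first requirement for such a family is that the state and its translate lie in the same phase. This is what fails for a chain of projective spins [OTT21].

### 6.3 Anomaly Matching

Let $\Lambda$ be trivial, and let $\beta^0,\beta^1$ be two actions of $G$ with bounded spread on the same spin system. Say that they have **matching anomalies** if there is a smooth $T(x)$, $x\in E_{N_0}$, with
$$\alpha^{T(gx)}\circ\beta^1_g=\beta^0_g\circ\alpha^{T(x)}.$$
This is a homotopy version of conjugacy, in the spirit of [TLE25, CGT25].

**Corollary 6.3.** *Two actions with matching anomalies can be realized, with ancillas, in exactly the same gapped phases.*

*Proof.* If $\psi$ is gapped and $\beta^0$-symmetric, then $\psi\circ\alpha^{T(x)}$ is a family over $E_{N_0}$ for $\beta^1$. Apply Corollary 6.2. For the converse, replace $T$ by $T^-$. ∎

**Remark 6.4.** Theorem 3.4 reduces the classification of symmetric phases to the homotopy theory of gapped states. It does not compute that homotopy theory. The proof uses ancillas and infinite range interactions, so it makes no claim about paths of finite range interactions on a fixed set of spins. We have treated spin systems and unitary symmetries only.
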